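\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}
\newtheorem{warning}[thm]{Warning}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathit{Sp}}
\newcommand{\Dg}{\mathcal{D}g}
\newcommand{\dgi}{\mathcal{D}g(k)^{idem}}
\newcommand{\dgf}{\mathcal{D}g(k)^{ft}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ML}{\mathcal{M}_{Loc}}
\newcommand{\MN}{\mathcal{M}_{Nis}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
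\newcommand{\A}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\iHom}{\underline{Hom}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Noncommutative Motives:\\ Localization, Rigidity and Computability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
There are two theories of noncommutative motives. Robalo's category $\SH_{nc}(k)$ imposes Nisnevich descent and receives a functor from the theory of Morel--Voevodsky. The category of Tabuada and Cisinski--Tabuada imposes localization. We compare them over an arbitrary commutative ring.

Our first main result is that localizing motives form the largest rigid subcategory of Robalo's category: a Nisnevich invariant is localizing if and only if it is nuclear. Every Nisnevich invariant agrees on proper dg-categories with a unique localizing one, and this approximation preserves monoidal structures. In particular the two theories have the same dualizable objects. We also prove that they differ over every non-zero ring.

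Our second main result measures the difference, before $\A^1$-localization. A motivic map from the point to the affine line over $\Q$ has a characteristic power series. Additive motives give the rational series and localizing motives give all series. We prove that Nisnevich motives give exactly the computable ones. In an appendix we show that $\SH_{nc}$ fails the gluing axiom of a six-functor formalism.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Notations}

We use the language of $(\infty,1)$-categories and most of the notations of \cite{nc1,nc2}. We fix a commutative ring $k$. Then $\dgi$ is the symmetric monoidal $(\infty,1)$-category of small dg-categories up to Morita equivalence. Its compact objects are the dg-categories of finite type \cite{TV}. They span $\dgf$, and $\dgi\simeq\Ind(\dgf)$.

A dg-category is \emph{proper} if all its complexes of morphisms are perfect over $k$. We do not ask for a generator. We write $\langle x\rangle$ for the thick subcategory generated by $x$. Verdier quotients are idempotent completed.

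An \emph{invariant} is a functor from $\dgi$ to a stable presentable $(\infty,1)$-category which preserves filtered colimits. Equivalently, it is a functor on $\dgf$. The target is $\Sp$ unless we say otherwise. An invariant is \emph{localizing} if it sends exact sequences to cofiber sequences. It is \emph{Nisnevich} if it sends $0$ to $0$ and the Nisnevich squares of \cite{nc1} to pullback squares.

\subsection{Previous Work}

\begin{enumerate}[1)]
\item Robalo \cite{nc1} introduced the symmetric monoidal category $\Fun_{Nis}(\dgf,\Sp)$ of Nisnevich invariants and its $\A^1$-localization $\SH_{nc}(k)$. The latter comes with a monoidal functor $\mathcal{L}:\SH(k)\to\SH_{nc}(k)$. In \cite{nc2} he proved that non-connective $K$-theory $K^S$ is the Nisnevich localization of connective $K$-theory $K^c$, and that $KH$ is the unit of $\SH_{nc}(k)$. He deduced that $KH$-modules in $\SH(k)$ embed in $\SH_{nc}(k)$ when $k$ is a field with resolution of singularities.

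\item Tabuada \cite{Tab08} and Cisinski--Tabuada \cite{CT11,CT12} constructed the universal localizing invariant, which is symmetric monoidal and whose unit corepresents $K^S$. See also \cite{BGT,HSS}, and \cite{Tab15} for the $\A^1$-invariant version, whose unit corepresents $KH$.

\item The appendix of \cite{nc2} observes that localizing invariants are Nisnevich, which gives a functor from the dual of $\SH_{nc}(k)$ to localizing motives. It does not say whether this functor is an equivalence, or what it remembers.

\item Efimov \cite{Efi} proved that the category of localizing motives is rigid. It follows that $M\mapsto K(M\otimes-)$ identifies it with the category of localizing invariants. Tan \cite{Tan} proved an analogue of Robalo's embedding with localizing motives as target. He also showed that the analogous functor without $\A^1$-invariance is not fully faithful.
\end{enumerate}

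\begin{notation}\label{cases}
We treat two cases at the same time. In the \emph{plain case}, $\N=\Fun_{Nis}(\dgf,\Sp)$ and $K=K^S$. In the \emph{$\A^1$-case}, $\N=\SH_{nc}(k)$, $K=KH$, and all invariants are assumed to be $\A^1$-invariant. In both cases we write
$$U_{Nis}:\dgi\to\MN,\qquad U:\dgi\to\ML$$
for the universal Nisnevich invariant and the universal localizing invariant, and $q:\MN\to\ML$ for the monoidal functor between their targets.
\end{notation}

\subsection{Present Work}

The tensor product of $\N$ is a Day convolution, and its definition makes no reference to localization. Our first result says that it nevertheless detects localization. We write $X^\vee=\iHom(X,\one)$. Following \cite{CS}, an object $F$ of $\N$ is \emph{nuclear} if $X^\vee\otimes F\to\iHom(X,F)$ is an equivalence for every compact object $X$.

\begin{thm}\label{thm1}
Let $k$ be any commutative ring. The formula $A\mapsto K(A\otimes-)$ defines a fully faithful, colimit preserving, symmetric monoidal functor $\iota:\ML\to\N$. For $F\in\N$ the following are equivalent:
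\begin{enumerate}[(a)]
\item $F$ is in the image of $\iota$;
\item $F$ is localizing;
\item $F$ is nuclear.
\end{enumerate}
Moreover, every $F\in\N$ receives a map $F^{loc}\to F$ from a localizing invariant which is an equivalence on all proper dg-categories. This map is unique up to equivalence.
\end{thm}

Full faithfulness and the equivalence of (a) and (b) are Efimov's self-duality theorem. The new assertions are the monoidality of $\iota$, the criterion (c) and the last two sentences. The theorem has a dual form.

\begin{thm}\label{thm2}
The functor $q:\MN\to\ML$ has a fully faithful symmetric monoidal left adjoint $\ell$. The image of $\ell$ is generated under colimits and shifts by the motives of proper dg-categories.
\end{thm}

Recall from \cite{Ram} that a stable presentably symmetric monoidal $(\infty,1)$-category is \emph{rigid} if and only if its unit is compact and it is generated by sequential colimits of trace-class maps. (Trace-class maps are recalled in Section \ref{sectrace}.) The category $\ML$ was defined by an initial property. It turns out to have a terminal one as well.

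\begin{cor}\label{corrigid}
$\ML$ is the rigidification of $\N$. That is, every colimit preserving symmetric monoidal functor from a rigid category to $\N$ factors uniquely through $\iota$. Moreover $\iota$ identifies the dualizable objects of $\ML$ with those of $\N$.
\end{cor}
\begin{proof}
The category $\ML$ is rigid by \cite{Efi}. By Lemma \ref{trace}(3), a sequential colimit of trace-class maps in $\N$ is nuclear. Monoidal functors preserve trace-class maps, so the first claim follows from Theorem \ref{thm1}. A dualizable object and its dual are both nuclear, which gives the second.
\end{proof}

For example, let $k$ be a field with resolution of singularities. Then $KH$-modules in $\SH(k)$ are generated by dualizable objects \cite{nc2}. So Robalo's embedding lands in localizing motives, and an embedding of the kind found by Tan follows from his.

\begin{cor}\label{corapprox}
Let $E$ be a Nisnevich invariant with values in any stable presentable $(\infty,1)$-category. There is a localizing invariant $E^{loc}$ with a map $E^{loc}\to E$ which is an equivalence on proper dg-categories. In particular $E$ sends exact sequences of proper dg-categories to cofiber sequences. If $E$ is symmetric monoidal, then so are $E^{loc}$ and this map.
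\end{cor}
\begin{proof}
Write $E=\overline E\circ U_{Nis}$. Put $E^{loc}=\overline E\circ\ell\circ q\circ U_{Nis}$ and use the counit $\ell q\to id$.
\end{proof}

One may hope that all objects of $\N$ are nuclear, so that the two theories coincide. This never happens.

\begin{thm}\label{thm3}
Let $k$ be a non-zero commutative ring. There is a compact object of $\SH_{nc}(k)$ which is not a localizing invariant. Hence Nisnevich descent does not imply localization, even in the presence of $\A^1$-invariance.
\end{thm}

Our second main result describes what separates the two theories. Take $k=\Q$ and the plain case. A map from $Spec\,\Q$ to $\A^1$ in $\N$ is the same as a map $f:U_{Nis}(\Q[x])\to\one$ in $\MN$. It induces a linear form $\Q[x]=HH_0(\Q[x])\to\Q$. Let $s_n(f)$ be its value on $x^n$, and put
\begin{equation}\label{defw}
w(f)=\exp\Big(-\sum_{n\geq1}s_n(f)\frac{t^n}{n}\Big)\in 1+t\Q[[t]].
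\end{equation}
If $f$ comes from a square matrix $M$, then $w(f)=\det(1-tM)$. The same definition makes sense for additive and for localizing motives. In the additive theory one gets exactly the rational series, by Almkvist's theorem \cite{Alm,Tab14}. In the localizing theory one gets all series \cite{Efi}.

\begin{thm}\label{thm4}
A series in $1+t\Q[[t]]$ is of the form $w(f)$, for a map $f$ from $Spec\,\Q$ to $\A^1$ in $\Fun_{Nis}(\Dg(\Q)^{ft},\Sp)$, if and only if its sequence of coefficients is computable.
\end{thm}

The definition of a Nisnevich square contains no reference to algorithms. Theorem \ref{thm4} can be read as a motivic counterpart of Higman's embedding theorem \cite{Hig}, which characterizes recursive presentability by finite presentability. Its proof has two parts.

\begin{enumerate}[Step 1)]
\item \emph{Every computable series occurs.} A register machine is a matrix $\Theta$ over a tensor power of the Toeplitz algebra. Running it to completion amounts to inverting $1-\Theta$. This is a Verdier quotient by a single object, so it preserves finite type. We obtain an exact sequence of dg-categories of finite type whose connecting map carries the output of the machine.

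\item \emph{Only computable series occur.} We lift Hochschild homology to a Nisnevich invariant with values in a derived category of computable complexes.
\end{enumerate}

Finally, \cite{nc2} proposes to study $\SH_{nc}$ through a six-functor formalism. We show in the Appendix that the gluing axiom already fails over the affine line.

\begin{warning}
Theorem \ref{thm4} concerns one target, in the plain case. We do not compute the mapping spaces into an arbitrary noncommutative space. We also do not decide whether, over a perfect field, every $\A^1$-invariant localizing motive comes from a $KH$-module in $\SH(k)$.
\end{warning}

\subsection{Credits}

The method behind Theorems \ref{thm1} and \ref{thm2} is due to Efimov \cite{Efi}. He showed that proper categories are colimits along trace-class functors, that every category has a resolution by such colimits, and that maps out of them are limits of $K$-theory spectra. Lemmas \ref{ff}, \ref{proper} and \ref{rees} are versions of these facts, and we prove them in the form we need. The outcome is analogous to the agreement of $KK$-theory and $E$-theory on nuclear $C^*$-algebras.

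The use of two sections of a quotient in Section \ref{secstep1} is Cuntz's notion of quasi-homomorphism \cite{Cun}. Machines which halt from every configuration go back to Davis \cite{Dav}. Garrabrant and Pak \cite{GP} simulated automata in group rings to produce wild generating series.

\section{Preliminaries}

\subsection{Nisnevich invariants}\label{secnis}

We need two facts about Nisnevich squares \cite{nc1,nc2}. First, every localizing invariant is Nisnevich. Second, if $T'\to T\to T''$ is an exact sequence whose three terms are of finite type, then the square formed by these three terms and $0$ is a Nisnevich square.

The category $\N$ is a monoidal localization of $\Fun(\dgf,\Sp)$. It is closed under colimits, so these are computed objectwise. For $B\in\dgf$, let $h_B\in\N$ be the localization of $\Sigma^\infty_+\Map(B,-)$. The objects $h_B$ are compact generators, the functor $B\mapsto h_B$ is contravariant and symmetric monoidal, and
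\begin{equation}\label{yoneda}
\Map^{Sp}(h_B,F)\simeq F(B),\qquad \iHom(h_B,F)\simeq F(B\otimes-).
\end{equation}
The category $\MN$ is $\Ind((\N^\omega)^{op})$, with $U_{Nis}(B)=h_B$.

\begin{prop}\label{unit}
The unit of $\N$ is $K$. Consequently $\Map^{Sp}(\one,U_{Nis}(A))\simeq K(A)$ for every $A$.
\end{prop}
\begin{proof}
The $\A^1$-case is proved in \cite{nc2}. In the plain case, let $F$ be a Nisnevich invariant. Apply $F$ to the split exact sequences $B\to B\times B'\to B'$ and $B\to\Fun(\Delta^1,B)\to B$, with $B$ and $B'$ of finite type, and pass to filtered colimits. This shows that $F$ is additive.

The functor $K^c$ is corepresented by the unit in additive motives \cite{Tab08,BGT,HSS}. Hence $\Map^{Sp}(K^c,F)\simeq F(k)$. By \cite{nc2}, the Nisnevich localization of $K^c$ is $K^S$. This proves the first claim. The second follows from (\ref{yoneda}) when $A$ is of finite type, and in general by filtered colimits.
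\end{proof}

In particular, an endomorphism of the functor $K$ which preserves the class $1\in K_0(k)$ is an equivalence.

\subsection{Trace-class maps}\label{sectrace}

\begin{defn}
A map $u:X\to Y$ in a symmetric monoidal $(\infty,1)$-category is \emph{trace-class} if there are an object $P$ and maps $ev:X\otimes P\to\one$ and $\eta:\one\to P\otimes Y$ such that $u\simeq(ev\otimes Y)\circ(X\otimes\eta)$. We call $P$ a \emph{witness}. A filtered diagram $(X_i)$ is a \emph{trace-class system} if every $i$ admits an arrow $i\to j$ such that $X_i\to X_j$ is trace-class.
\end{defn}

Symmetric monoidal functors, covariant or contravariant, preserve trace-class maps and their witnesses.

\begin{lemma}\label{trace}
Let $u:X\to Y$ be trace-class with witness $P$ in a closed symmetric monoidal $(\infty,1)$-category, and let $Z$ be any object.
\begin{enumerate}[(1)]
\item The map $u$ factors through $P^\vee$.
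\item There is a map $\iHom(Y,Z)\to X^\vee\otimes Z$ whose composites with $Y^\vee\otimes Z\to\iHom(Y,Z)$ and with $X^\vee\otimes Z\to\iHom(X,Z)$ are the maps induced by $u$.
\item There is a map $\iHom(Z,X)\to Z^\vee\otimes Y$ whose composites with $Z^\vee\otimes X\to\iHom(Z,X)$ and with $Z^\vee\otimes Y\to\iHom(Z,Y)$ are the maps induced by $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
The three maps are
\begin{gather*}
X\xrightarrow{ev}P^\vee\xrightarrow{\eta}P^\vee\otimes P\otimes Y\to Y,\\
\iHom(Y,Z)\xrightarrow{\eta}P\otimes Y\otimes\iHom(Y,Z)\to P\otimes Z\xrightarrow{ev}X^\vee\otimes Z,\\
\iHom(Z,X)\xrightarrow{\eta}\iHom(Z,X)\otimes P\otimes Y\to\iHom(Z,X\otimes P)\otimes Y\xrightarrow{ev}Z^\vee\otimes Y.
\end{gather*}
Each assertion reduces to the equation $u\simeq(ev\otimes Y)\circ(X\otimes\eta)$.
\end{proof}

\begin{lemma}\label{ff}
Let $\Phi:\C\to\D$ be a colimit preserving symmetric monoidal functor between stable presentably symmetric monoidal $(\infty,1)$-categories. Assume that $\Map^{Sp}(\one,Z)\to\Map^{Sp}(\one,\Phi Z)$ is an equivalence for every $Z$. If $X$ is the colimit of a trace-class system, then $\Map^{Sp}(X,Z)\to\Map^{Sp}(\Phi X,\Phi Z)$ is an equivalence for every $Z$.
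\end{lemma}
\begin{proof}
Let $\Delta(X,Z)$ be the fiber of the map in question. Suppose that $X_i\to X_j$ is trace-class with witness $P$. The restriction map factors as
$$\Map^{Sp}(X_j,Z)\to\Map^{Sp}(\one,P\otimes Z)\to\Map^{Sp}(X_i,Z),$$
and $\Phi$ carries this factorization to the corresponding one in $\D$. Hence $\Delta(X_j,Z)\to\Delta(X_i,Z)$ factors through $\Delta(\one,P\otimes Z)=0$. So the pro-spectrum $(\Delta(X_i,Z))_i$ is zero. Its limit is $\Delta(X,Z)$.
\end{proof}

\subsection{Proper dg-categories}

\begin{lemma}\label{proper}
Let $A$ be a proper dg-category, written as a filtered colimit of dg-categories $B_i$ of finite type. Then $(B_i)$ is a trace-class system in $\dgf$.
\end{lemma}
\begin{proof}
Fix $i$, write $B=B_i$, and let $\varphi:B\to A$ be the structure map. Put $P=\Fun(B,\Perf(k))$, and let $ev:B\otimes P\to\Perf(k)$ be the evaluation. We first show that $\varphi$ lies in the image of $P\otimes A\to\Fun(B,A)$.

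For $V,W\in P$ and $a,a'\in A$, the map
$$Hom(V,W)\otimes A(a,a')\to Hom(V\otimes a,W\otimes a')$$
is a quasi-isomorphism, because $A(a,a')$ is perfect. So $P\otimes A\to\Fun(B,A)$ is fully faithful.

A dg-category of finite type is smooth \cite{TV}. Hence every object of $\Fun(B,A)$ is compact in the category $\Fun(B,\Ind A)$ of all bimodules. The bar resolution of the diagonal of $A$ writes $\varphi$ as a colimit of bimodules
$$A(a_n,\varphi(-))\otimes A(a_{n-1},a_n)\otimes\dots\otimes A(a_0,a_1)\otimes a_0.$$
As $A$ is proper, each of these has the form $V\otimes a_0$ with $V\in P$. A compact object in the localizing subcategory generated by compact objects lies in their thick closure. So $\varphi$ comes from an object $\eta\in P\otimes A$, which means that $\varphi\simeq(ev\otimes A)\circ(B\otimes\eta)$.

Now write $P$ as a filtered colimit of dg-categories of finite type. The object $\eta$ comes from $P'\otimes B_j$, for some $P'\to P$ with $P'$ of finite type and some $i\to j$. This gives a trace-class functor $B\to B_j$ with witness $P'$. It agrees with the transition functor after composition with $B_j\to A$. Since $B$ is compact, the two agree after enlarging $j$.
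\end{proof}

A dg-category is \emph{finite cell} if it has finitely many objects and is freely generated by finitely many homogeneous arrows $g_1,\dots,g_m$, with $dg_i$ a polynomial in $g_1,\dots,g_{i-1}$. Every dg-category is equivalent to a filtered colimit of these.

\begin{lemma}\label{rees}
A localizing invariant which vanishes on proper dg-categories is zero. The motives of proper dg-categories generate $\ML$ under colimits and shifts.
\end{lemma}
\begin{proof}
It is enough to write a finite cell dg-category $A$ as a Verdier quotient of a proper one, because the kernel is then proper too.

Give each $g_i$ a positive integer weight, at least as large as the weight of every monomial in $dg_i$. Let $F_nA(x,y)$ be the span of the paths of weight at most $n$. It is a perfect subcomplex, and it is zero for $n<0$. Let $\widehat A$ have objects $(x,n)$, with $x\in A$ and $n\in\Z$, and put
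$$\widehat A((x,m),(y,n))=F_{n-m}A(x,y).$$
It is proper. The identity of $x$ defines a map $\tau:(x,n)\to(x,n+1)$.

The $\widehat A$-module $\colim_n\widehat A(-,(y,n))$ sends $(x,m)$ to $A(x,y)$. It inverts all the maps $\tau$, and it is obtained from $\widehat A(-,(y,0))$ by attaching cones of such maps. It is therefore the localization of this representable module. So the quotient of $\Perf(\widehat A)$ by the cones of the maps $\tau$ is $\Perf(A)$.
\end{proof}

\subsection{Two dg-categories of finite type}\label{sectwo}

The category $\dgf$ is closed under tensor products and finite colimits. So we stay in finite type when we adjoin a morphism, adjoin a homotopy between two closed morphisms, or take the quotient by one object. To \emph{invert} a morphism is to take the quotient by its cone.

\begin{construction}\label{consB}
Let $\B$ be the category of perfect complexes over the free $k$-linear category with two objects $e,G$ and three arrows
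$$b:e\to G,\qquad a:G\to G,\qquad \lambda:G\to e.$$
It is of finite type. The algebra $\End(e)$ is free on the elements $z_n=\lambda a^nb$, for $n\geq0$. The quotient $\B/\langle e\rangle$ is $\Perf(k[x])$, with $x$ the image of $a$.
\end{construction}

\begin{construction}\label{consT}
Let $\T=k\langle S,S^*\rangle/(S^*S-1)$ be the Toeplitz algebra. The word $S^*S$ does not overlap itself, so the dg-algebra $k\langle S,S^*,h\rangle$ with $dh=S^*S-1$ is a resolution of $\T$. Hence $\Perf(\T)$ is of finite type.

Put $\pi=1-SS^*$. Let $o=\pi\T$ be the corresponding summand of the free right module $\T$, with inclusion $v_0:o\to\T$ and projection $v_0^*:\T\to o$. Put $v_n=S^nv_0$ and $v_n^*=v_0^*(S^*)^n$. Then $\End(o)=k$, and $Hom(o,\T)$ is free on the $v_n$. We have
$$Sv_n=v_{n+1},\qquad S^*v_{n+1}=v_n,\qquad S^*v_0=0,\qquad v_0^*S=0,\qquad v_n^*v_n=1.$$
\end{construction}

\section{Proofs}

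\subsection{Proof of Theorem \ref{thm1}: localizing invariants are the nuclear objects}

For $A\in\dgi$ put $\iota(A)=K(A\otimes-)$. Tensor products preserve exact sequences, so $\iota$ is a localizing invariant with values in $\N$. If $B$ is of finite type, then $\iota(B)=h_B^\vee$ by (\ref{yoneda}) and Proposition \ref{unit}. This gives $\iota$ a lax monoidal structure on $\dgf$, which extends to $\dgi$ by filtered colimits. In the same way, the canonical maps $h_B^\vee\otimes F\to\iHom(h_B,F)$ extend to natural maps
$$\alpha_{A,F}:\iota(A)\otimes F\to F(A\otimes-),\qquad A\in\dgi,\ F\in\N.$$
The lax monoidal structure map $\iota(A)\otimes\iota(A')\to\iota(A\otimes A')$ is $\alpha_{A,\iota(A')}$.

\begin{prop}\label{alpha}
The map $\alpha_{A,F}$ is an equivalence if $A$ is proper, and also if $F$ is localizing.
\end{prop}
\begin{proof}
Let $A=\colim B_i$ be proper. By Lemma \ref{proper}, every $i$ admits $i\to j$ such that $h_{B_j}\to h_{B_i}$ is trace-class. Lemma \ref{trace}(2) gives a map
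$$\iHom(h_{B_i},F)\to h_{B_j}^\vee\otimes F$$
whose composites with $\alpha_{B_i,F}$ and with $\alpha_{B_j,F}$ are the transition maps. So the colimit of the maps $\alpha_{B_i,F}$ is bijective on the homotopy groups of every value. This proves the first claim.

If $F$ is localizing, the source and the target of $\alpha_{A,F}$ are both localizing invariants of $A$. The second claim follows from the first and Lemma \ref{rees}.
\end{proof}

\noindent\emph{The functor $\iota$.} Each $\iota(A')$ is localizing, so Proposition \ref{alpha} shows that $\iota$ is symmetric monoidal. It therefore induces a colimit preserving symmetric monoidal functor $\iota:\ML\to\N$.

The map $\Map^{Sp}(\one,U(A))\to\Map^{Sp}(\one,\iota(A))$ is an endomorphism of $K$ which preserves $1$, so it is an equivalence. Both units are compact. Hence the hypothesis of Lemma \ref{ff} holds for all objects of $\ML$. By Lemmas \ref{ff} and \ref{proper}, the map
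$$\Map^{Sp}(U(A),Z)\to\Map^{Sp}(\iota(A),\iota(Z))$$
is an equivalence for $A$ proper. By Lemma \ref{rees}, $\iota$ is fully faithful.

\medskip
\noindent\emph{The approximation.} Let $R$ be the right adjoint of $\iota$, and put $F^{loc}=\iota RF$. It is localizing, because it is built from the invariants $\iota(A)$ by colimits and shifts. Let $G$ be the cofiber of the counit $F^{loc}\to F$. Since $\iota$ is fully faithful, $\Map^{Sp}(\iota(Z),G)=0$ for all $Z$.

Let $A=\colim B_i$ be proper, and let $B_i\to B_j$ be trace-class with a witness $P$ of finite type. By Lemma \ref{trace}(1), the map $h_{B_j}\to h_{B_i}$ factors through $h_P^\vee=\iota(P)$. So $G(B_i)\to G(B_j)$ factors through $\Map^{Sp}(\iota(P),G)=0$, and therefore $G(A)=0$. Thus $F^{loc}\to F$ is an equivalence on proper dg-categories.

\medskip
\noindent\emph{The three conditions.} We have just seen that (a) implies (b). If $F$ is localizing, then so is $G$, and $G=0$ by Lemma \ref{rees}. So (b) implies (a). Proposition \ref{alpha} shows that (b) implies (c), because every compact object of $\N$ lies in the thick closure of the $h_B$.

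Assume (c). Then $\alpha_{A,F}$ is an equivalence for $A$ of finite type, hence for all $A$. Evaluating at $k$ gives
$$F(A)\simeq(\iota(A)\otimes F)(k).$$
The right hand side is a localizing invariant of $A$. So (c) implies (b).

\medskip
\noindent\emph{Uniqueness.} Let $F'\to F$ be a map from a localizing invariant which is an equivalence on proper dg-categories. By (a) it factors uniquely through $F^{loc}$. The map $F'\to F^{loc}$ is an equivalence by Lemma \ref{rees}. \qed

\subsection{Proof of Theorem \ref{thm2}: the monoidal left adjoint}

By Proposition \ref{unit}, the map $\Map^{Sp}(\one,U_{Nis}(A))\to\Map^{Sp}(\one,U(A))$ is an endomorphism of $K$ which preserves $1$. So $q$ satisfies the hypothesis of Lemma \ref{ff}.

Let $\mathcal P\subseteq\MN$ be the localizing subcategory generated by the motives of proper dg-categories. It contains the unit and is closed under tensor products. By Lemmas \ref{ff} and \ref{proper},
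\begin{equation}\label{adj}
\Map^{Sp}(X,Z)\simeq\Map^{Sp}(qX,qZ)\qquad\text{for }X\in\mathcal P,\ Z\in\MN.
\end{equation}
In particular $q|_{\mathcal P}$ is fully faithful. It preserves colimits, so it is essentially surjective by Lemma \ref{rees}. Hence it is a symmetric monoidal equivalence. Let $\ell$ be its inverse followed by the inclusion of $\mathcal P$. Formula (\ref{adj}) says that $\ell$ is left adjoint to $q$. \qed

\subsection{Proof of Theorem \ref{thm3}: Nisnevich descent does not imply localization}

We work in the $\A^1$-case. The idea is to force infinitely many independent elements to be invertible by finitely many relations. We use Constructions \ref{consB} and \ref{consT}.

\begin{construction}
Start from $\B\otimes\Perf(\T)$. Adjoin a closed morphism $\delta:e\otimes\T\to G\otimes\T$ of degree zero, and a homotopy
\begin{equation}\label{delta}
\delta\simeq(a\otimes S)\circ\delta\circ(1\otimes S^*)+b\otimes\pi.
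\end{equation}
Then invert the endomorphism $D=(\lambda\otimes1)\circ\delta$ of $e\otimes\T$. Call the result $T$. Put $\epsilon=e\otimes o$ and $T'=\langle\epsilon\rangle\subseteq T$. Both $T$ and $T/T'$ are of finite type.
\end{construction}

\begin{lemma}\label{units}
The endomorphisms $z_n$ of $\epsilon$ are invertible in $H^0(T)$.
\end{lemma}
\begin{proof}
Induction on $n$, using (\ref{delta}), gives
$$\delta\circ(1\otimes v_n)=a^nb\otimes v_n,\qquad(1\otimes v_n^*)\circ\delta=a^nb\otimes v_n^*.$$
We abbreviate $1\otimes v_n$ to $v_n$, and likewise for $v_n^*$. Composing with $\lambda\otimes 1$ gives $Dv_n=v_nz_n$ and $v_n^*D=z_nv_n^*$. So $v_n^*D^{-1}v_n$ is a two-sided inverse of $z_n$.
\end{proof}

\begin{lemma}\label{noncompact}
The motive $U(T')$ is not compact in $\ML$.
\end{lemma}
\begin{proof}
Let $\Lambda_m=k[z_0^{\pm1},\dots,z_m^{\pm1}]$ and $\Lambda=\colim\Lambda_m$. Represent $\B$ in complexes of $\Lambda$-modules as follows. Send $e$ to $\Lambda$ and $G$ to $\Lambda[x]$. Let $b$ be the inclusion, let $a$ be multiplication by $x$, and put $\lambda(x^n)=z_n$. Represent $\Perf(\T)$ by the functor $Hom(o,-)$.

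On the tensor product of these representations, put $\delta(v_n)=x^n\otimes v_n$. Then (\ref{delta}) holds, and $D$ is the invertible operator $v_n\mapsto z_nv_n$. So we obtain a representation of $T$. It sends $\epsilon$ to $\Lambda$, and hence restricts to a functor $T'\to\Perf(\Lambda)$ with $z_n\mapsto z_n$.

Suppose that $U(T')$ is compact. Then $U(T')\to U(\Lambda)=\colim U(\Lambda_m)$ factors through some $U(\Lambda_m)$. By Lemma \ref{units}, $z_{m+1}$ has a class in $KH_1(T')$. So the class of $z_{m+1}$ in $KH_1(\Lambda)$ comes from $KH_1(\Lambda_m)$.

Choose a map from $k$ to a field $L$. For Laurent polynomial rings over $L$, the group $KH_1=K_1$ is the group of units. We conclude that $z_{m+1}$ belongs to $L[z_0^{\pm1},\dots,z_m^{\pm1}]$, which is absurd.
\end{proof}

Let $B$ be of finite type, and suppose that $h_B$ is localizing. By Theorem \ref{thm1} it is nuclear. It is also compact, so $h_B^\vee\otimes h_B\to\iHom(h_B,h_B)$ is an equivalence and $h_B$ is dualizable. Its dual $\iota(B)$ is then dualizable too, hence compact in $\N$. Since $\iota$ is fully faithful and preserves colimits, $U(B)$ is compact.

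Now $U(T')$ is the fiber of $U(T)\to U(T/T')$. By Lemma \ref{noncompact}, at least one of $h_T$ and $h_{T/T'}$ is not localizing. \qed

\subsection{Proof of Theorem \ref{thm4}: the affine line and computable series}

In this section $k=\Q$ and we are in the plain case.

\subsubsection{Every computable series occurs}\label{secstep1}

A \emph{machine} has finitely many states and $r$ registers with values in $\mathbb N$. A \emph{configuration} is a state together with an element of $\mathbb N^r$. Each state carries one instruction, of one of the following kinds:
\begin{itemize}
\item increment a register and pass to a given state;
\item test a register, passing to one state if it is zero, and otherwise decrementing it and passing to another;
\item branch to two distinct states;
\item stop.
\end{itemize}
We distinguish an initial state and one stopping state, called accepting.

\begin{lemma}\label{machine}
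Let $g:\mathbb N\to\mathbb N$ be computable. There is a machine such that:
\begin{enumerate}[(1)]
\item every run, from every configuration, is finite;
\item from the initial state with registers $(n,0,\dots,0)$ there are exactly $g(n)$ accepting runs, and each ends with registers $(n,0,\dots,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an algorithm for $g$. Put $p(n,y)=g(n)+1$ if it stops on the input $n$ within $y$ steps, and $p(n,y)=0$ otherwise. The function $p$ is primitive recursive. So it is computed by a program of nested loops, each controlled by a private register which only decreases while that loop runs \cite{MR}. Such a program terminates from every state and for all values of the registers.

The machine repeats the following pass. It clears the auxiliary registers, computes $p(n,y)$ into a register $z$ without changing $n$ or $y$, and increments $y$. It leaves this loop when $z\neq0$, and decrements $z$ once.

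It then repeats a second pass. If $z=0$, it stops without accepting. Otherwise it decrements $z$ and branches. One branch starts the second pass again. The other clears all registers except the first and accepts. This gives (2).

For (1), start from any configuration. The current pass terminates. If the machine then begins the first pass again, it does so with some values of $n$ and $y$, and from that point on it computes $p$ correctly. Since $p(n,y)\neq0$ for all large $y$, it leaves the first loop. The second loop decreases $z$.
\end{proof}

\begin{prop}\label{realize}
Let $(c_n)_{n\geq0}$ be a computable sequence of rational numbers. There are a dg-category $T$ of finite type, an object $\epsilon\in T$ with $\End(\epsilon)\simeq\Q$, and a functor $\B\to T$ which sends $e$ to $\epsilon$ and $z_n$ to $c_n$.
\end{prop}
\begin{proof}
Write $c_n=(g_1(n)-g_2(n))/g_3(n)$, with $g_i:\mathbb N\to\mathbb N$ computable and $g_3\geq1$. Choose machines for the $g_i$ as in Lemma \ref{machine}, all with $r$ registers.

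Start from $\Perf(R)$, where $R=\T^{\otimes r}$. Put $\epsilon=o^{\otimes r}$ and $H=Hom(\epsilon,-)$. Then $H(\epsilon)=\Q$, and $H(R)$ has a basis indexed by $\mathbb N^r$. If $H(s)$ is a quasi-isomorphism, then $\epsilon$ is left orthogonal to the cone of $s$. So inverting $s$ does not change $H$. We will do this finitely many times.

Consider a machine with $m$ states. The space $H(R^m)$ has the configurations as a basis. The operator which sends a configuration to the sum of its successors comes from a matrix $\Theta\in\End(R^m)$. Indeed, on the relevant tensor factor an increment is $S$, a decrement is $S^*$, and a successful zero test is $\pi$.

By Lemma \ref{machine}(1) and K\"onig's lemma, $H(\Theta)$ is locally nilpotent. So $H(1-\Theta)$ is invertible, with inverse $\sum_jH(\Theta)^j$, and we invert $1-\Theta$. We do this for the three machines.

Let $G=\T\otimes o^{\otimes(r-1)}$. It is a summand of $R$, and $H(G)$ has the basis $(v_n)$. Take the entry of $(1-\Theta)^{-1}$ going from the initial state to the accepting state, and compress it to $G$. By Lemma \ref{machine}(2) we obtain endomorphisms $D_1,D_2,D_3$ of $G$ such that
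$$H(D_i)(v_n)=g_i(n)v_n.$$
The endomorphisms $D_3$ and $1-S^*$ of $G$ are invertible on $H(G)$. Invert them too, and call the resulting dg-category $T$.

Define $\B\to T$ by $e\mapsto\epsilon$, $G\mapsto G$, $b\mapsto v_0$, $a\mapsto S$ and
$$\lambda\mapsto v_0^*\circ(1-S^*)^{-1}\circ(D_1-D_2)\circ D_3^{-1}.$$
The map $v_0^*\circ(1-S^*)^{-1}$ sends every $v_n$ to $1$. So $z_n=\lambda a^nb$ is sent to $c_n$.
\end{proof}

Let $1-\sum_{n\geq0}c_nt^{n+1}$ be a computable series, and take $T$ as in Proposition \ref{realize}. The exact sequence $\Perf(\Q)\to T\to T/\langle\epsilon\rangle$ consists of dg-categories of finite type. So it is a Nisnevich square, and
\begin{equation}\label{fiberone}
\fib\big(U_{Nis}(T)\to U_{Nis}(T/\langle\epsilon\rangle)\big)\simeq\one.
\end{equation}

The quotient functor $\B\to\Perf(\Q[x])$ has two sections $\sigma$ and $\sigma'$. They send the free module to $G$, with $x\mapsto a$ and $x\mapsto a+b\lambda$ respectively. So $\sigma'-\sigma$ lifts to a map
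$$U_{Nis}(\Q[x])\to N:=\fib\big(U_{Nis}(\B)\to U_{Nis}(\Q[x])\big).$$
The functor $\B\to T$ sends $\langle e\rangle$ into $\langle\epsilon\rangle$. It therefore induces a map from $N$ to the fiber (\ref{fiberone}). Let $f:U_{Nis}(\Q[x])\to\one$ be the composite.

It remains to compute $w(f)$. Hochschild homology is localizing. So it sends $N\to\one$ to the map $HH(\End(e))\to HH(\Q)$ induced by $z_n\mapsto c_n$. Moreover $HH_0(\End(e))\to HH_0(\B)$ is injective, because the quotient functor has a section. In $HH_0(\B)[[t]]$ we have
\begin{align*}
\sum_{n\geq1}\frac{t^n}{n}\big(\tr(a+b\lambda)^n-\tr a^n\big)
&=-\tr\log(1-ta-tb\lambda)+\tr\log(1-ta)\\
&=-\tr\log\big(1-t\lambda(1-ta)^{-1}b\big)\\
&=-\tr\log\Big(1-\sum_{n\geq0}z_nt^{n+1}\Big).
\end{align*}
Here we used that $\tr\log$ is additive on products and that the trace is cyclic. The last expression lies in $HH_0(\End(e))[[t]]$. Substituting $c_n$ for $z_n$ in it and using (\ref{defw}), we find
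$$w(f)=1-\sum_{n\geq0}c_nt^{n+1}.$$

\subsubsection{Only computable series occur}

\begin{construction}
A \emph{computable complex} is a complex of $\Q$-vector spaces with a homogeneous basis, indexed by a decidable subset of $\mathbb N$, for which the degree and the differential are computable functions. These complexes and the computable homogeneous linear maps form a pretriangulated dg-category $\C$. Let $\D$ be the idempotent completion of the quotient of $\C$ by its acyclic objects.

The forgetful functor $\D\to D(\Q)$ is conservative. Indeed, suppose that $X\in\D$ has image zero. The object $X\oplus X[1]$ comes from $\C$, since it is the cone of an endomorphism of an object of $\C$. It is acyclic, so it is zero in $\D$.
\end{construction}

\begin{prop}\label{effective}
Hochschild homology lifts to a functor $HH^{\mathit{eff}}:\Dg(\Q)^{ft}\to\D$. If $A$ is finite cell, then $HH^{\mathit{eff}}(\Perf(A))$ is the Hochschild complex of $A$ with its basis of tuples of paths.
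\end{prop}
\begin{proof}
We first work with strict dg-categories, in Tabuada's model structure for quasi-equivalences \cite{Tab05}. Its generating cofibrations and generating trivial cofibrations are finite cell attachments between finite cell dg-categories.

The Hochschild complex of a finite cell dg-category is computable. A dg-functor between two of them is given by finitely many polynomials, so it induces a computable map. This defines a functor $H$ from finite cell dg-categories to $\D$, and $H$ inverts quasi-equivalences.

Finite cell dg-categories are finitely presentable, and every cofibrant dg-category is a filtered colimit of them. So $H$ extends by filtered colimits to a functor from cofibrant dg-categories to $\Ind(\D)$. A pushout of a generating trivial cofibration along a map to a cofibrant object is a filtered colimit of quasi-equivalences between finite cell dg-categories. Hence $H$ inverts it. It follows that $H$ inverts trivial cofibrations between cofibrant objects. By Ken Brown's lemma it inverts all quasi-equivalences between them.

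So $H$ is defined on the $(\infty,1)$-category $\Dg(\Q)$ of dg-categories up to quasi-equivalence. This category is compactly generated, and its compact objects are the retracts of finite cell dg-categories \cite{TV}. On these, $H$ takes values in $\D$ and lifts $HH$. Let $H':\Dg(\Q)\to\Ind(\D)$ be the extension of this restriction by filtered colimits.

Let $T$ be of finite type, viewed as an idempotent complete triangulated object of $\Dg(\Q)$. It is the filtered colimit of its full subcategories $A'$ which have finitely many objects and generate $T$. We claim that each $A'$ is compact in $\Dg(\Q)$. For any dg-category $C$, the space $\Map(A',C)$ is the pullback of
$$\Map(T,\Perf(C))\longrightarrow\prod_{Ob(A')}\Perf(C)^{\simeq}\longleftarrow\prod_{Ob(A')}C^{\simeq}.$$
All three terms commute with filtered colimits in $C$, which proves the claim.

The inclusions between the subcategories $A'$ are Morita equivalences. So $H'$ inverts them, because $\D\to D(\Q)$ is conservative. Hence $H'(T)\simeq H(A')$ belongs to $\D$, and we put $HH^{\mathit{eff}}(T)=H'(T)$.
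\end{proof}

The functor $HH$ is a Nisnevich invariant and $\D\to D(\Q)$ is conservative. So $HH^{\mathit{eff}}$ is a Nisnevich invariant as well, and it induces an exact functor $\MN\to\Ind(\D)$.

Let $f:U_{Nis}(\Q[x])\to\one$ be any map. It gives a morphism in $\D$ from the Hochschild complex $C(\Q[x])$ to $C(\Q)$. Both are objects of $\C$. So this morphism is represented by computable chain maps
$$C(\Q[x])\xleftarrow{\ u\ }Y\xrightarrow{\ u'\ }C(\Q),$$
with $u$ a quasi-isomorphism.

Given $n$, enumerate the pairs $(y,y')\in Y_0\times C_1(\Q[x])$ until one satisfies
$$dy=0\quad\text{and}\quad u(y)=x^n+dy'.$$
Both conditions are decidable. Such a pair exists, because $u$ is a quasi-isomorphism. Then $s_n(f)=u'(y)\in C_0(\Q)=\Q$. So the sequence $(s_n(f))$ is computable, and by (\ref{defw}) so is $w(f)$. This completes the proof of Theorem \ref{thm4}. \qed

\appendix
\section{Appendix: On the Six-Functor Formalism}

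This section does not use the results above. A map of rings $f:k\to k'$ induces a functor
$$f_*:\SH_{nc}(k')\to\SH_{nc}(k),\qquad(f_*F)(A)=F(A\otimes_kk'),$$
with a left adjoint $f^*$. Let $i$ be a closed immersion with open complement $j$. The gluing axiom of a motivic six-functor formalism asks that
$$j_\sharp j^*F\to F\to i_*i^*F$$
be a cofiber sequence. In particular, an object $F$ with $j^*F=0$ must lie in the image of $i_*$.

\begin{prop}
Let $L$ be a field and $k=L[x]$. Let $i$ be the closed immersion defined by $x$, and $j$ its complement. There is a localizing invariant $F\in\SH_{nc}(k)$ with $j^*F=0$ which is not in the image of $i_*$.
\end{prop}
\begin{proof}
Put
$$F(A)=\fib\big(KH(A)\to KH(A[1/x])\big).$$
It is an $\A^1$-invariant localizing invariant. Restriction of scalars from $k[1/x]$ to $k$ is right adjoint to base change and preserves filtered colimits. So $j^*F$ is the localization of the restriction of $F$ to $k[1/x]$-linear dg-categories, and this restriction is zero.

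Suppose that $F\simeq i_*G$. Both sides preserve filtered colimits. So $F(A)$ depends only on $A\otimes_kL$, for every dg-category $A$. Consider the flat $k$-algebras
$$A_1=k[y]/(y^2),\qquad A_2=k[y]/(y^2-xy).$$
They have the same reduction modulo $x$.

By nil-invariance of $KH$, we have $F(A_1)=F(k)$, and $\pi_{-1}F(k)=0$. The algebra $A_2$ is non-negatively graded with $L$ in degree zero, so $KH(A_2)=K(L)$. On the other hand $A_2[1/x]=k[1/x]\times k[1/x]$. Hence $\pi_{-1}F(A_2)$ is the cokernel of the diagonal $\Z\to\Z^2$, which is $\Z$. This is a contradiction.
\end{proof}

\end{document}
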